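\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\lle}{\preccurlyeq}

\begin{document}

\title[Sharp mean values of Dirichlet polynomials]{Sharp mean values of Dirichlet polynomials between the second and fourth moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M_p(N,T)$ be the largest value of $\int_{-T}^T|\sum_{n\le N}a_nn^{it}|^p\,dt$ when $\sum|a_n|^2=1$. In 1971, Montgomery conjectured a bound for this quantity for $2\le p\le4$ as a route to the Density Hypothesis. In 1991, Bourgain found a counterexample. We show that this counterexample is extremal: the Lindel\"of Hypothesis for Dirichlet $L$-functions implies that
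\[
\M_p(N,T)=T^{o(1)}\Big(N^{p/2}+T\big(1+N/\sqrt T\big)^{p/2-1}\Big)
\]
for all $N$, $T$ and $2\le p\le 4$. The upper bound extends to twists by the characters of any modulus. It comes from a large values estimate which, under the same hypothesis, improves that of Guth and Maynard and does not require bounded coefficients. A weaker form follows from the zero-free half-plane $\Re(s)>7/8$.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a positive integer, let $T\ge1$, and put $Q=qT$. We write $\F$ for the family of pairs $\xi=(\chi,t)$, where $\chi$ is a Dirichlet character modulo $q$ and $|t|\le T$. Integration over $\F$ means summation over $\chi$ and integration over $t$. For a complex sequence $a=(a_n)_{n\le N}$ we set
\[
D_a(\xi)=\sum_{n\le N}a_n\chi(n)n^{it},\qquad \|a\|^2=\sum_{n\le N}|a_n|^2 .
\]
Our subject is the size of $\int_\F|D_a|^p$. The basic case is $q=1$, for which we define
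\begin{equation}\label{def-Mp}
\M_p(N,T)=\max_{\|a\|=1}\int_{-T}^{T}\Big|\sum_{n\le N}a_nn^{it}\Big|^p\,dt .
\end{equation}

Zero density estimates rest on bounds for such integrals. The case $p=2$ is used in Ingham's theorem \cite{Ing} of 1937 and in its explicit form due to Kadiri, Lumley and Ng \cite{KLN}. The case $p=4$ follows by squaring the polynomial. In 1971 Montgomery \cite{Mon71} conjectured that the same shape of bound holds in between, namely
\begin{equation}\label{montgomery}
\M_p(N,T)\ll_\eps N^\eps\big(N^{p/2}+T\big)\qquad(2\le p\le4).
\end{equation}
This would give the Density Hypothesis. Bourgain \cite{Bou91} showed that \eqref{montgomery} is false: it fails for coefficients supported on an interval of length about $N/\sqrt T$. The conjecture was then restated for bounded coefficients (see \cite[Chapter 7]{Mon94}). This left the true size of \eqref{def-Mp} undetermined.

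Most work on the problem is phrased in terms of large values. Suppose that $|a_n|\le1$, that $N\le T\le N^2$, and that $|\sum_{n\le N} a_nn^{it}|\ge N^\sigma$ at $R$ points of $[-T,T]$ which are at least $1$ apart. The second and fourth moments give
\begin{equation}\label{classical}
R\ll_\eps T^\eps\min\big(TN^{1-2\sigma},\,N^{4-4\sigma}\big).
\end{equation}
For $\sigma>\frac34$ there are well-known improvements by Montgomery \cite{Mon71}, Huxley \cite{Hux}, Jutila \cite{Jut}, Heath-Brown \cite{HB79} and Bourgain \cite{Bou00}. In that range the method of Hal\'asz and Tur\'an \cite{HT} shows that the Lindel\"of Hypothesis implies the expected bound $R\ll N^{2-2\sigma+\eps}$. The method gives nothing for $\sigma\le\frac34$, even on the Riemann Hypothesis. Guth and Maynard \cite{GM} passed this point by proving
\begin{equation}\label{guthmaynard}
R\ll_\eps T^\eps\big(N^{2-2\sigma}+N^{18/5-4\sigma}+TN^{12/5-4\sigma}\big),
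\end{equation}
which can improve on \eqref{classical} when $\sigma>\frac7{10}$. Chen, Gupta and Li \cite{CGL} obtained a version with characters.

We shall use a hypothesis on character sums. For $\frac12\le\theta<1$ it reads
\begin{equation}\label{CS}
\CS(\theta):\qquad \sum_{h\le H}\psi(h)\ll_\eps H^\theta m^\eps
\end{equation}
for all $\eps>0$, all $H\ge1$, and all non-principal characters $\psi$ to all moduli $m$. By Perron's formula, \eqref{CS} holds if $L(s,\psi)\ll_\eps(m|s|)^\eps$ for $\Re(s)\ge\theta+\eps$. In particular the Lindel\"of Hypothesis for Dirichlet $L$-functions implies $\CS(\frac12)$. By Littlewood's classical argument (see \cite[\S14.2]{Tit} and \cite[\S5.7]{IK}), $\CS(\theta)$ also holds if no Dirichlet $L$-function vanishes in $\Re(s)>\theta$. The preprint \cite{OAI} proves this non-vanishing for $\theta=\frac78$. Proofs of the Riemann Hypothesis \cite{Alp}, and of its extension to Dedekind zeta functions (see the account in \cite{Out}), have since been announced. The latter, applied to cyclotomic fields, gives $\CS(\frac12)$. We have not examined these proofs, so we keep the hypothesis visible in every statement.

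Our main result determines $\M_p(N,T)$ under $\CS(\frac12)$. We write
\[
\Delta=\Delta(N)=1+\frac{N^2}{Q}.
\]

\begin{thm}\label{thm-mean}
Assume $\CS(\theta)$. Let $N\ge1$, $2\le p\le4$ and $\eps>0$. Then every sequence $(a_n)_{n\le N}$ satisfies
\begin{equation}\label{mean}
\int_\F|D_a(\xi)|^p\,d\xi\ll_\eps Q^\eps\Big(N^{p/2}+Q\,\Delta^{\theta(p/2-1)}\Big)\|a\|^p .
\end{equation}
For $\theta=\frac12$ and $q=1$ this is best possible apart from the factor $Q^\eps$. More precisely, $\CS(\frac12)$ implies
\begin{equation}\label{sharp}
1\ll\frac{\M_p(N,T)}{N^{p/2}+T\big(1+N/\sqrt T\big)^{p/2-1}}\ll_\eps T^\eps .
\end{equation}
\end{thm}

The lower bound in \eqref{sharp} is unconditional and comes from Bourgain's example. The upper bound is deduced from a mean square estimate on an arbitrary part of the family.

\begin{thm}\label{thm-set}
Assume $\CS(\theta)$. Let $W\subset\F$ be a set of measure $R$. Then, for $N\ge1$ and $\eps>0$,
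\begin{equation}\label{set}
\int_W|D_a(\xi)|^2\,d\xi\ll_\eps Q^\eps\Big(N+\big(QR\,\Delta^{\theta}\big)^{1/2}\Big)\|a\|^2 .
\end{equation}
\end{thm}

\begin{cor}\label{cor-large}
Assume $\CS(\theta)$. Let $(\chi_1,t_1),\dots,(\chi_R,t_R)\in\F$ satisfy $|t_i-t_j|\ge1$ whenever $i\ne j$ and $\chi_i=\chi_j$. If $|D_a|\ge V\|a\|>0$ at each of these points, then
\[
R\ll_\eps(QN)^\eps\big(NV^{-2}+Q\Delta^\theta V^{-4}\big).
\]
\end{cor}

In the situation of \eqref{classical}, the case $\theta=\frac12$ gives, for every $\sigma$,
\begin{equation}\label{new}
R\ll_\eps T^\eps\big(N^{2-2\sigma}+T^{1/2}N^{3-4\sigma}\big).
\end{equation}
The last term is the geometric mean of the last two terms of \eqref{guthmaynard}. It already appears in \cite[\S12]{GM}, together with further terms, for bounded coefficients when $T\le N^{6/5}$ and $\sigma\ge\frac7{10}$. With $\theta=\frac78$, which needs only \cite{OAI}, the last term of \eqref{new} becomes $T^{1/8}N^{15/4-4\sigma}$. These bounds are compared in Section \ref{table}.

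There is also a counting form of the result.

\begin{cor}\label{cor-energy}
Assume $\CS(\frac12)$.
\begin{enumerate}
\item Let $A$ be a set of integers in $(N/2,N]$ and let $1\le H\le N^2$. The number of solutions in $A$ of $|n_1n_2-n_3n_4|\le H$ is
\[
\ll_\eps N^\eps\big(H^{1/2}|A|^2+H|A|^3/N\big).
\]
\item Let $N\le q$ and let $A$ be a set of integers in $[1,N]$ coprime to $q$. The number of solutions in $A$ of $n_1n_2\equiv n_3n_4\pmod q$ is
\[
\ll_\eps q^\eps\big((1+N/\sqrt q)|A|^2+N|A|^3/q\big).
\]
\end{enumerate}
\end{cor}

In (1) the divisor bound gives only $N^\eps H|A|^2$. For $H\le N^2/4$, an interval of length $H^{1/2}$ attains the first term, and the whole interval $(N/2,N]$ attains the second.

We do not settle Montgomery's conjecture for bounded coefficients, nor do we determine $\M_p(N,T)$ when $p>4$ and $T>N^2$. Our constants are not explicit.

The new step is to show that an unusually large mean square on $W$ forces a proportionally larger one for a longer polynomial. Repeating this leads to a contradiction with the ordinary mean value theorem. The next section describes how this is done.

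\section{Setting up the proof}

\subsection{Comparing two lengths}
We fix a set $W\subset\F$ of measure $R$ and assume $\CS(\theta)$. All sequences are supported on integers coprime to $q$, which is no loss. Let $\lambda(N)$ be the maximum of $\int_W|D_a|^2$ over sequences with $\|a\|\le1$ supported on $[1,N]$. Let $\lambda^*(N)$ be the same maximum over sequences supported on $(N/2,N]$. Theorem \ref{thm-set} is a bound for $\lambda(N)$.

We introduce an integer parameter $r$ and work under the conditions
\begin{equation}\label{parameters}
Q^{1/2}\le N\le Q,\qquad 1\le r\le Q,\qquad (r,q)=1 .
\end{equation}
We put $\LL=\log(3Q)$. The notation $X\lle Y$ means that $X\ll_\eps r^cQ^\eps Y$ for every $\eps>0$, with some absolute constant $c$. At the end $r$ will be a small power of $Q$, so such factors are harmless. The core of the article is the following inequality.

\begin{prop}\label{prop-step}
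Under \eqref{parameters},
\[
\lambda^*(N)\ll\LL^4\,\frac{\lambda(8rN)}{r}+E,\qquad\text{where}\quad E\lle(QR\Delta^\theta)^{1/2}.
\]
The constant in $\ll$ is absolute.
\end{prop}

What matters is the factor $1/r$. Without it the inequality would be trivial.

\subsection{A kernel and a comb}
Let $G=\R_{>0}\times(\Z/q\Z)^\times$. We write its elements as $z=(z_\infty,z_q)$, and let $dz$ be the product of $dz_\infty/z_\infty$ and counting measure. Positive integers coprime to $q$, and their ratios, are regarded as elements of $G$. For real $s$ we put $e_s=(e^{s/T},1)$. Each $\xi=(\chi,t)$ is a character of $G$, namely $\xi(z)=\chi(z_q)z_\infty^{it}$.

Fix a smooth function $\kappa:\R_{>0}\to[0,1]$ with $\kappa(1/v)=\kappa(v)$, equal to $1$ on $[\frac14,4]$ and supported in $[\frac18,8]$. Our kernel is
\begin{equation}\label{def-Phi}
\Phi(z)=\kappa(z_\infty)\int_W\xi(z)\,d\xi .
\end{equation}
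By orthogonality of characters and Plancherel's theorem,
\begin{equation}\label{plancherel}
\Phi(1/z)=\overline{\Phi(z)},\qquad \int_G|\Phi(z)|^2\,dz\le2\pi qR .
\end{equation}

Next fix a smooth function $\omega\ge0$ supported in $[\frac14,\frac12]$ with $\int\omega=1$. For $u\in G$ define the \emph{comb}
\begin{equation}\label{def-nu}
\nu(u)=\sum_{\substack{x\ge1\\ x\equiv u_q\ (\mathrm{mod}\ q)}}\frac Qx\,\omega\Big(T\log\frac{u_\infty}{x}\Big).
\end{equation}
It is supported just to the right of the integers and has mean value $1$.

Let $I$ be the set of integers in $(N/2,N]$ coprime to $q$, and let $a$ be supported on $I$. By a \emph{kernel} we mean a bounded measurable function $f$ on $G$ which vanishes unless $\frac18\le z_\infty\le8$. For a kernel $f$ and $k\in\{1,r\}$ we define
\[
F_f(u)=\sum_{y\in I}\overline{a_y}\,f(u/y),\qquad [f]_k^2=\frac Nq\int_G\nu(ku)\,|F_f(u)|^2\,du .
\]
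Each $[\,\cdot\,]_k$ is a seminorm. Inserting \eqref{def-nu} gives
\begin{equation}\label{unfold}
[f]_k^2=\sum_{(x,q)=1}\frac Nx\int\omega(s)\,\big|F_f(xe_s/k)\big|^2\,ds .
\end{equation}
Since $F_f(u)$ vanishes unless $N/16<u_\infty\le8N$, only the terms with
\begin{equation}\label{range}
kN/32\le x\le 8kN
\end{equation}
contribute. We let $J$ be the set of integers in $[N/32,8rN]$ coprime to $q$.

Thus $[f]_1$ samples $F_f$ near the integers, while $[f]_r$ samples it near the fractions with denominator $r$. We shall see that $[\Phi]_1\ge\frac12\int_W|D_a|^2$ and $[\Phi]_r^2\ll\lambda^*(N)\lambda(8rN)/r$ when $\|a\|\le 1$. Proposition \ref{prop-step} therefore amounts to showing that the two seminorms of $\Phi$ are nearly equal.

\subsection{How the integers are exchanged with the fractions}
Let $f$ be a kernel with $f(1/z)=\overline{f(z)}$. For fixed $y_1,y_2\in I$ the substitution $u=y_1y_2/v$ preserves the measure on $G$. It also preserves the product of the two values of the kernel, because
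\[
f(u/y_1)\overline{f(u/y_2)}=f(y_2/v)\overline{f(y_1/v)}=f(v/y_1)\overline{f(v/y_2)} .
\]
Writing $\beta_u(y)=\overline{a_y}f(u/y)$, we obtain the exact identity
\begin{multline}\label{exchange}
\int_G\nu(u)\sum_{y_1,y_2\in I}\nu\Big(\frac{ry_1y_2}{u}\Big)\beta_u(y_1)\overline{\beta_u(y_2)}\,du\\
=\int_G\nu(rv)\sum_{y_1,y_2\in I}\nu\Big(\frac{y_1y_2}{v}\Big)\beta_v(y_1)\overline{\beta_v(y_2)}\,dv .
\end{multline}
If the inner combs are replaced by $1$, the two sides become $\frac qN[f]_1^2$ and $\frac qN[f]_r^2$.

In arithmetic terms, both sides of \eqref{exchange} run over the solutions of $ry_1y_2-xx'=qh$ with $h$ of size about $r\Delta$. For fixed $x$ this is a congruence modulo $x$, and for fixed $x'$ it is a congruence modulo $x'$. In each case the average over $h$ allows us to remove the congruence by means of \eqref{CS}.

\subsection{The ingredients}
To turn this into a proof we need:
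\begin{itemize}
\item the classical mean value theorem, for very long and for short polynomials (Lemma \ref{lem-MV});
\item a bound for the cost of replacing an inner comb by $1$ (Lemmas \ref{lem-cong} and \ref{lem-comb});
\item a separate treatment of the places where too many fractions $x/y$, with $a_y\ne0$, lie close together (Lemmas \ref{lem-cells} and \ref{lem-crowded}). This is what allows unbounded coefficients.
\end{itemize}

Several of these devices have precedents. Exchanging a modulus with its complementary divisor is a standard step, used for instance in the asymptotic large sieve \cite{CIS}. Replacing a sum over all pairs by a sum over the edges of a graph with small eigenvalues is the mixing lemma of Alon and Chung \cite{AC}. Recursions which compare the norms of a bilinear form at different lengths are central to Heath-Brown's papers \cite{HB79,HB95}.

\section{Preliminary lemmas}

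The norm of a matrix always means its operator norm on $\ell^2$. We use the following fact several times. If each row of a matrix is repeated at most $k_1$ times and each column at most $k_2$ times, deletion being allowed, then the norm is multiplied by at most $(k_1k_2)^{1/2}$. In a congruence, $\bar q$ denotes the inverse of $q$.

\subsection{The second and fourth moments}

\begin{lem}\label{lem-MV}
For $N\ge1$ we have $\int_\F|D_a|^2\ll(Q+N)\|a\|^2$. Consequently $\lambda(N)\ll N$ if $N\ge Q$, and $\lambda(N)\ll_\eps Q^\eps(QR)^{1/2}$ if $N\le Q^{1/2}$.
\end{lem}

\begin{proof}
The first statement is Gallagher's mean value theorem \cite{Gal}; see also \cite[Chapter 6]{Mon71}. If $N\le Q^{1/2}$, we apply it to $D_a^2$ and use the divisor bound. This gives $\int_\F|D_a|^4\ll_\eps Q^{1+\eps}\|a\|^4$, and Cauchy's inequality on $W$ gives the last statement.
\end{proof}

\subsection{Products in a short interval of residues}
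For an integer $m\ge1$, a real number $H>0$ and $u,v\in\Z/m\Z$, let
\[
E_{m,H}(u,v)=\#\{h\in\Z:\ 1\le h\le H,\ uv\equiv h\ (\mathrm{mod}\ m)\}-\frac Hm .
\]
The next lemma is the only place where \eqref{CS} is used.

\begin{lem}\label{lem-cong}
The matrix $E_{m,H}$ has norm $\ll_\eps H^\theta m^\eps$.
\end{lem}

\begin{proof}
We split the matrix into $O_\eps(m^\eps)$ blocks according to the values $d_1=(u,m)$ and $d_2=(v,m)$. Fix one block and put $d=(d_1d_2,m)$ and $m_0=m/d$. Write $u=d_1u'$ and $v=d_2v'$, where $u'$ is a unit modulo $m/d_1$ and $v'$ is a unit modulo $m/d_2$. Both $d_1$ and $d_2$ divide $d$, so $u'$ and $v'$ define units modulo $m_0$. The integer $c=d_1d_2/d$ is also a unit modulo $m_0$.

The congruence $uv\equiv h\pmod m$ holds if and only if $d\mid h$ and $cu'v'\equiv h/d\pmod{m_0}$. Hence, on this block,
\[
E_{m,H}(u,v)=\frac1{\varphi(m_0)}\sum_{\psi\ (\mathrm{mod}\ m_0)}\overline{\psi}(cu'v')\,S(\psi),
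\]
where
\[
S(\psi)=\sum_{h\le H/d}\psi(h)-\mathbf 1_{\psi=\psi_0}\,\frac Hd\,\frac{\varphi(m_0)}{m_0}
\]
and $\psi_0$ is the principal character. We claim that $S(\psi)\ll_\eps(H/d)^\theta m^\eps$. If $H<d$, the sum over $h$ is empty and $|S(\psi)|\le H/d\le(H/d)^\theta$. If $H\ge d$, the claim is \eqref{CS} for $\psi\ne\psi_0$, while M\"obius inversion gives $S(\psi_0)\ll_\eps m^\eps$.

Viewed as a matrix indexed by $u',v'\in(\Z/m_0\Z)^\times$, the expression above has norm $\max_\psi|S(\psi)|$. Our block repeats each of its rows at most $d/d_1$ times and each of its columns at most $d/d_2$ times. Since $d\le d_1d_2$ and $\theta\ge\frac12$, the block has norm $\ll_\eps d^{1/2}(H/d)^\theta m^\eps\le H^\theta m^\eps$.
\end{proof}

\subsection{Replacing the comb by its mean}

\begin{lem}\label{lem-comb}
Assume \eqref{parameters}. Let $m\in J$ and $\frac14\le s\le\frac12$. The matrix
\[
\Big(\nu\Big(\frac{ry_1y_2}{me_s}\Big)-1\Big)_{y_1,y_2\in I}
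\]
has norm $\lle N\Delta^{\theta-1}$.
\end{lem}

\begin{proof}
Put $P=ry_1y_2$. The integers $x$ in \eqref{def-nu} are those with $mx\equiv P\pmod q$. We write $mx=P-qh$, so that $h\equiv\bar qP\pmod m$. This gives
\[
\nu\Big(\frac P{me_s}\Big)=m\sum_{h\equiv\bar qP\ (\mathrm{mod}\ m)}\frac QP\,\Psi\Big(\frac{hQ}P\Big),
\]
where
\[
\Psi(v)=\Big(1-\frac vT\Big)^{-1}\omega\Big(-T\log\Big(1-\frac vT\Big)-s\Big)\quad(v<T),
\]
and $\Psi(v)=0$ for $v\ge T$. On the support of $\Psi$ we have $\frac12\le-T\log(1-v/T)\le1$. Hence $1-v/T\ge1/e$ and $\frac13\le v\le1$ there. It follows that each derivative of $\Psi$ is bounded uniformly in $T$ and $s$. A change of variable gives $\int\Psi=1$.

The number of positive integers up to a real number $h$ in the class $\bar qP$ modulo $m$ is $h/m+E_{m,h}(\bar qry_1,y_2)$. Partial summation therefore gives
\[
\nu\Big(\frac P{me_s}\Big)-1=-m\int_{H_0/12}^{H_0}\Psi_1\Big(\frac{hQ}{ry_1y_2}\Big)E_{m,h}(\bar qry_1,y_2)\,\frac{dh}{h^2},
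\]
where $\Psi_1(v)=v^2\Psi'(v)$ and $H_0=rN^2/Q$. The limits of integration come from $rN^2/4<P\le rN^2$.

By Mellin inversion, $\Psi_1(v)=\int w(\tau)v^{i\tau}\,d\tau$ with $\int|w|\ll1$. Multiplying the entries of a matrix by $(y_1y_2)^{-i\tau}$ does not change its norm. So the factor $\Psi_1$ multiplies the norm by $O(1)$.

Since $m\ge N/32$, the maps $y_1\mapsto\bar qry_1$ and $y_2\mapsto y_2$ from $I$ to $\Z/m\Z$ take each value at most $1+32r$ times. By Lemma \ref{lem-cong} the norm in question is $\lle mH_0^{\theta-1}$. Finally $m\le8rN$ and $H_0\ge N^2/Q\ge\Delta/2$.
\end{proof}

\subsection{Counting fractions in cells}
A \emph{cell} is a set of the form
\[
\cc=\{z\in G:\ j<T\log z_\infty<j+1,\ z_q=b\},\qquad j\in\Z,\quad b\in(\Z/q\Z)^\times .
\]
The cells are disjoint and cover $G$ up to a null set. The inverse $\cc^{-1}$ of a cell is a cell. We say that a pair $(x,y)\in J^2$ \emph{meets} $\cc$ if $xe_s/(ry)\in\cc$ for some $s\in[0,1]$. Each pair meets at most two cells. For non-empty sets $A,B\subset J$ we define
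\[
M_{B,A}(\cc)=\#\{(x,y)\in B\times A:\ (x,y)\text{ meets }\cc\}.
\]
Until the end of the proof of Proposition \ref{prop-step} we put
\begin{equation}\label{def-H}
H=128r^2N^2/Q,\qquad\text{so that}\quad\Delta\le H\lle\Delta .
\end{equation}

\begin{lem}\label{lem-cells}
Assume \eqref{parameters}, and write $M=M_{B,A}$.
\begin{enumerate}
\item Let $S$ be either $|A|$ or $|B|$. If $\mu\ge256HS/N$, then
\[
\sum_{\cc:\ M(\cc)>\mu}M(\cc)^2\lle|A||B|+\frac{\Delta^{2\theta}S^2}{\mu}.
\]
\item If $\min(|A|,|B|)\le N\Delta^{\theta-1}$, then $\sum_\cc M(\cc)^2\lle\Delta^\theta|A||B|$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $(x,y)$ and $(x',y')$ meet the same cell. Then $xy'\equiv x'y\pmod q$ and $|\log(xy'/x'y)|\le2/T$. All four integers are at most $8rN$, so
\begin{equation}\label{determinant}
xy'-x'y=qh\qquad\text{with}\quad h\in\Z,\quad|h|\le H .
\end{equation}
This condition is symmetric in the roles of $A$ and $B$. We therefore give the proof of (1) for $S=|A|$ only.

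For $(x,y)\in B\times A$ define
\begin{align*}
P_0(x,y)&=\#\{(x',y')\in B\times A:\ xy'=x'y\},\\
P_1(x,y)&=\#\{(y',h):\ y'\in A,\ 1\le|h|\le H,\ \bar qxy'\equiv h\ (\mathrm{mod}\ y)\}.
\end{align*}
By \eqref{determinant}, $M(\cc)\le P_0(x,y)+P_1(x,y)$ whenever $(x,y)$ meets $\cc$. If we choose $x$ and $y'$ first, the divisor bound gives
\begin{equation}\label{P0}
\sum_{(x,y)\in B\times A}P_0(x,y)\lle|A||B| .
\end{equation}
The deviation of $P_1$ from its expected value is
\[
\delta(x,y)=P_1(x,y)-\frac{2H|A|}{y}=\sum_{y'\in A}\big(E_{y,H}(\bar qx,y')+E_{y,H}(-\bar qx,y')\big).
\]
A residue class modulo $y$ contains at most $1+256r$ elements of $J$. So for each $y\in A$, Lemma \ref{lem-cong} gives $\sum_{x\in B}\delta(x,y)^2\lle H^{2\theta}|A|$. Hence
\begin{equation}\label{P1}
\sum_{(x,y)\in B\times A}\delta(x,y)^2\lle\Delta^{2\theta}|A|^2 .
\end{equation}

Now let $(x,y)$ meet a cell with $M(\cc)>\mu$. We claim that
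\begin{equation}\label{pointwise}
M(\cc)\le2P_0(x,y)+\frac{16\,\delta(x,y)^2}{\mu}.
\end{equation}
If $M(\cc)>2P_0$, then $P_1>M(\cc)/2$. Also $2H|A|/y\le64H|A|/N\le\mu/4$. Therefore $\delta>M(\cc)/4>\mu/4$, and $M(\cc)<4\delta<16\delta^2/\mu$. This proves \eqref{pointwise}.

We sum \eqref{pointwise} over the cells with $M(\cc)>\mu$ and over the $M(\cc)$ pairs which meet each of them. Every pair occurs at most twice, so (1) follows from \eqref{P0} and \eqref{P1}.

For (2) we take $S=\min(|A|,|B|)$ and $\mu=256H\Delta^{\theta-1}$. Then $\Delta^\theta\le\mu\lle\Delta^\theta$. The cells with $M(\cc)\le\mu$ contribute at most $2\mu|A||B|$, and (1) applies to the others.
\end{proof}

\section{Proof of the main theorems}

In Sections \ref{sec-choice}--\ref{sec-exchange} we assume \eqref{parameters} and prove Proposition \ref{prop-step}. We may suppose that $\lambda^*(N)>0$.

\subsection{Choice of the coefficients}\label{sec-choice}
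Let $a^*$ be a sequence of norm $1$ on $I$ which attains $\lambda^*(N)$. Its entries of modulus at most $1/(2\sqrt N)$ form a sequence of norm at most $\frac12$. The corresponding polynomial has norm at most $\frac12\lambda^*(N)^{1/2}$ in $L^2(W)$.

We sort the other entries into $O(\LL)$ classes $2^{-j-1}<|a^*_y|\le2^{-j}$. By the triangle inequality, the polynomial of some class $A$ has norm $\gg\lambda^*(N)^{1/2}/\LL$ in $L^2(W)$. This class has at most $4^{j+1}$ elements. Let $a$ be the restriction of $\frac12a^*$ to $A$. Then
\begin{equation}\label{choice}
|a_y|\le|A|^{-1/2},\qquad \Lambda:=\int_W|D_a(\xi)|^2\,d\xi\gg\frac{\lambda^*(N)}{\LL^2}.
\end{equation}
From now on $F_f$ and $[f]_k$ are formed with this sequence.

\subsection{Bounding $[\Phi]_1$ and $[\Phi]_r$}

\begin{lem}\label{lem-ends}
We have $[\Phi]_1\ge\Lambda/2$ and $[\Phi]_r^2\ll\lambda^*(N)\lambda(8rN)/r$.
\end{lem}

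\begin{proof}
Let $\frac14\le s\le\frac12$. For $x,y\in I$ we have $\kappa(xe^{s/T}/y)=1$, so
\[
\sum_{x\in A}a_xF_\Phi(xe_s)=\int_W|D_a(\xi)|^2e^{its/T}\,d\xi .
\]
Since $|ts/T|\le\frac12$, the real part is at least $\Lambda/2$. As $\|a\|\le1$, Cauchy's inequality gives $\sum_{x\in A}|F_\Phi(xe_s)|^2\ge\Lambda^2/4$. The first bound now follows from \eqref{unfold}.

For the second, write $\kappa(v)=\int\tilde\kappa(\tau)v^{i\tau}\,d\tau$, where $\int|\tilde\kappa|\ll1$. Let $a^\tau$ be the sequence $(a_yy^{i\tau})$. Then
\[
F_\Phi(u)=\int\tilde\kappa(\tau)\,u_\infty^{i\tau}\,K_\tau(u)\,d\tau,\qquad K_\tau(u)=\int_W\xi(u)\overline{D_{a^\tau}(\xi)}\,d\xi .
\]
For any sequence $b$ of norm $1$ on $J$,
\[
\Big|\sum_{x\in J}b_xK_\tau(xe_s/r)\Big|\le\int_W|D_b(\xi)D_{a^\tau}(\xi)|\,d\xi\le\big(\lambda(8rN)\lambda^*(N)\big)^{1/2}.
\]
By duality and Minkowski's inequality,
\[
\sum_{x\in J}|F_\Phi(xe_s/r)|^2\ll\lambda^*(N)\lambda(8rN).
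\]
We insert this in \eqref{unfold} with $k=r$. By \eqref{range}, the terms which occur have $x\in J$ and $N/x\le32/r$.
\end{proof}

\subsection{Bounding the contribution of the crowded cells}
Put
\[
M_0=M_{J,A},\qquad \mu_0=256H|A|/N .
\]
We call a cell $\cc$ \emph{crowded} if $M_0(\cc)>\mu_0$ or $M_0(\cc^{-1})>\mu_0$. Let $f$ be equal to $\Phi$ on the cells which are not crowded and to $0$ elsewhere, and let $g=\Phi-f$. The definition of a crowded cell is invariant under inversion, so $f(1/z)=\overline{f(z)}$.

\begin{lem}\label{lem-crowded}
For $k\in\{1,r\}$ we have $[g]_k^2\lle QR\Delta^\theta$.
\end{lem}

\begin{proof}
We first show that every non-empty set $B\subset J$ satisfies
\begin{equation}\label{crowded-count}
\sum_{\cc\ \text{crowded}}M_{B,A}(\cc)^2\lle\Delta^\theta|A||B| .
\end{equation}
If $|B|\le N\Delta^{\theta-1}$, this follows from Lemma \ref{lem-cells}(2). Suppose that $|B|>N\Delta^{\theta-1}$. For a crowded cell, $M_{B,A}(\cc)$ is at most the larger of $M_0(\cc)$ and $M_0(\cc^{-1})$, and this larger number exceeds $\mu_0$. We apply Lemma \ref{lem-cells}(1) to the sets $J$ and $A$. Since $\theta\ge\frac12$, the left side of \eqref{crowded-count} is at most
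\[
2\sum_{\cc:\ M_0(\cc)>\mu_0}M_0(\cc)^2\lle|A|N+\frac{\Delta^{2\theta}|A|^2}{\mu_0}\lle\Delta^{2\theta-1}|A|N\le\Delta^\theta|A||B| .
\]
This proves \eqref{crowded-count}.

For $x\in J$ define
\[
b(x,s)=|A|^{-1/2}\sum_{y\in A}\Big|g\Big(\frac{xe_s}{ry}\Big)\Big|,\qquad Y(x)=\int_0^1b(x,s)^2\,ds .
\]
By \eqref{unfold}, \eqref{range} and \eqref{choice} we have $[g]_k^2\ll\sum_{x\in J}Y(x)$. (For $k=1$ we write the integer $x$ of \eqref{unfold} as $rx/r$, and note that $rx\in J$.)

Put $U=T\int_G|g|^2$. By \eqref{plancherel}, $U\le2\pi QR$. Cauchy's inequality gives $Y(x)\le NU$. The $x$ with $Y(x)\le U/|J|$ contribute at most $U$ in total. The others fall into $O(\LL)$ classes $B$, on each of which $\Gamma<Y(x)\le2\Gamma$ for some $\Gamma>0$. For such a class,
\[
\Gamma|B|\le\sum_{x\in B}Y(x)=|A|^{-1/2}\sum_{(x,y)\in B\times A}\int_0^1b(x,s)\Big|g\Big(\frac{xe_s}{ry}\Big)\Big|\,ds .
\]
We split each integral according to the cell containing $xe_s/(ry)$. Only crowded cells which are met by $(x,y)$ contribute. By Cauchy's inequality, such a cell contributes at most $(2\Gamma)^{1/2}(T\int_\cc|g|^2)^{1/2}$. Hence
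\begin{align*}
\Gamma|B|&\le\Big(\frac{2\Gamma}{|A|}\Big)^{1/2}\sum_{\cc\ \text{crowded}}M_{B,A}(\cc)\Big(T\int_\cc|g|^2\Big)^{1/2}\\
&\le\Big(\frac{2\Gamma U}{|A|}\sum_{\cc\ \text{crowded}}M_{B,A}(\cc)^2\Big)^{1/2}.
\end{align*}
With \eqref{crowded-count} this gives $\Gamma|B|\lle U\Delta^\theta$. Summing over the classes proves the lemma.
\end{proof}

\subsection{Applying the exchange to the other cells}\label{sec-exchange}

\begin{lem}\label{lem-exchange}
We have $\big|[f]_1^2-[f]_r^2\big|\lle QR\Delta^\theta$.
\end{lem}

\begin{proof}
We start from \eqref{exchange}. A point $u$ which contributes to the left side has the form $u=me_s$ with $m\in J$ and $\frac14\le s\le\frac12$. A point $v$ which contributes to the right side satisfies $rv=me_s$ under the same conditions. In both cases the inner comb is $\nu(ry_1y_2/(me_s))$. By Lemma \ref{lem-comb} we may replace it by $1$, and we obtain
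\[
\big|[f]_1^2-[f]_r^2\big|\lle\frac Nq\cdot N\Delta^{\theta-1}\sum_{k\in\{1,r\}}\int_G\nu(ku)\sum_{y\in A}|a_yf(u/y)|^2\,du .
\]
After the substitution $u=yz$, the integral is at most
\[
\int_G|f(z)|^2\rho_k(z)\,dz,\qquad\text{where}\quad\rho_k(z)=\frac1{|A|}\sum_{y\in A}\nu(kyz).
\]

Suppose that $f(z)\ne0$. Then $\frac18\le z_\infty\le8$, and $z$ lies in a cell $\cc$ with $M_0(\cc)\le\mu_0$. We expand $\rho_k(z)$ by \eqref{def-nu}. A non-zero term, indexed by $(x,y)$, has $z=xe_s/(ky)$ for some $s\in[\frac14,\frac12]$. So $x$ satisfies \eqref{range}, and the pair $(rx/k,y)$ belongs to $J\times A$ and meets $\cc$. There are thus at most $\mu_0$ non-zero terms, and each is $O(Q/(N|A|))$. By \eqref{def-H},
\[
\rho_k(z)\ll\frac{Q\mu_0}{N|A|}=\frac{256\,QH}{N^2}\lle1 .
\]
By \eqref{plancherel} the integral is $\lle qR$. The lemma follows, since $N^2\Delta^{\theta-1}\le Q\Delta^\theta$.
\end{proof}

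\begin{proof}[Proof of Proposition \ref{prop-step}]
By the triangle inequality,
\[
[\Phi]_1\le[\Phi]_r+[g]_1+[g]_r+\big|[f]_1^2-[f]_r^2\big|^{1/2}.
\]
We insert \eqref{choice} and Lemmas \ref{lem-ends}, \ref{lem-crowded} and \ref{lem-exchange}. This gives
\[
\frac{\lambda^*(N)}{\LL^2}\ll\Big(\frac{\lambda^*(N)\lambda(8rN)}{r}\Big)^{1/2}+E_0,\qquad E_0\lle(QR\Delta^\theta)^{1/2}.
\]
If the first term on the right is the larger, then $\lambda^*(N)\ll\LL^4\lambda(8rN)/r$. Otherwise $\lambda^*(N)\ll\LL^2E_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-set}}
Let $0<\eta<\frac12$. By Lemma \ref{lem-MV} we may suppose that $N\le Q$ and that $Q$ is large in terms of $\eta$. The least prime not dividing $q$ is $O(\LL)$. Let $r$ be the least power of this prime which exceeds $Q^\eta$. Then $(r,q)=1$ and $Q^\eta<r\le Q^{2\eta}$.

A dyadic decomposition and Cauchy's inequality give
\[
\lambda(N)\le\sum_{0\le j\le\log_2N}\lambda^*(2^{-j}N).
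\]
We apply Proposition \ref{prop-step} to the terms with $2^{-j}N\ge Q^{1/2}$, and Lemma \ref{lem-MV} to the others. Both $\lambda$ and $\Delta$ are non-decreasing. Hence, for every $N\in[1,Q]$,
\begin{equation}\label{recursion}
\frac{\lambda(N)}N\le c_1\LL^5\,\frac{\lambda(8rN)}{8rN}+c_2\,Q^{c_3\eta}(QR)^{1/2}\,\frac{\Delta(N)^{\theta/2}}N .
\end{equation}
Here $c_1$ and $c_3$ are absolute, and $c_2$ depends on $\eta$ and on the constants in \eqref{CS}.

The function $\Delta(N)^{\theta/2}/N=(N^{-2}+Q^{-1})^{\theta/2}N^{\theta-1}$ is decreasing. So the last term of \eqref{recursion} does not grow when we iterate. After at most $1+1/\eta$ steps the length $N'$ exceeds $Q$, and then $\lambda(N')/N'\ll1$ by Lemma \ref{lem-MV}. We conclude that
\[
\lambda(N)\ll_\eta\LL^{5+5/\eta}\Big(N+Q^{c_3\eta}\big(QR\,\Delta(N)^\theta\big)^{1/2}\Big).
\]
Taking $\eta$ small in terms of $\eps$ proves \eqref{set}. \qed

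\subsection{Proof of Theorem \ref{thm-mean}}
\subsubsection{The upper bound}
Let $\|a\|=1$, so that $|D_a|\le N^{1/2}$. If $N\ge Q$, then \eqref{mean} follows from this and Lemma \ref{lem-MV}. Suppose that $N\le Q$. Let $R(V)$ be the measure of the set on which $|D_a|>V$. Theorem \ref{thm-set}, applied to this set, gives
\begin{equation}\label{distribution}
R(V)\ll_\eps Q^\eps\big(NV^{-2}+Q\Delta^\theta V^{-4}\big).
\end{equation}
Lemma \ref{lem-MV} gives $R(V)\ll QV^{-2}$. We use the latter bound when $V^2\le\Delta^\theta$, and \eqref{distribution} otherwise. For $1\le V\le N^{1/2}$ and $2\le p\le4$ we find
\[
V^pR(V)\ll_\eps Q^\eps\big(N^{p/2}+Q\Delta^{\theta(p/2-1)}\big).
\]
The set where $|D_a|\le1$ contributes at most $2Q$. Summing over $O(\LL)$ dyadic values of $V$ proves \eqref{mean}, and with it the upper bound in \eqref{sharp}.

\subsubsection{The lower bound}
We may take $N$ to be an integer. A sequence with a single non-zero term gives $\M_p\ge2T$. The indicator function of $(N/2,N]$, on the range $|t|\le1$, gives $\M_p\gg N^{p/2}$. These two bounds suffice if $N<4\sqrt T$. They also suffice if $T<N$, since then $T^{3/2-p/4}N^{p/2-1}\le N^{p/2}$.

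In the remaining case we use Bourgain's example. Let $K=\lfloor N/(4\sqrt T)\rfloor\ge1$, and let $a$ be the indicator function of $\{N-j:\ 0\le j<K\}$. For $|t|\le T$,
\[
\Big|t\log\Big(1-\frac jN\Big)+\frac{tj}N\Big|\le\frac{TK^2}{N^2}\le\frac1{16}.
\]
Suppose that $t$ is within $N/(4K)$ of a multiple of $2\pi N$. Then each $((N-j)/N)^{it}$ has argument at most $\frac5{16}$ in absolute value, so $|D_a|\ge K/2$. Since $T\ge N$, these $t$ fill a subset of $[-T,T]$ of measure $\gg T/K$. As $\|a\|^2=K$, we get $\M_p\gg TK^{p/2-1}$. This completes the proof of \eqref{sharp}. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor-large}]
Let $W$ be the union of the sets $\{\chi_j\}\times(t_j-\frac12,t_j+\frac12)$. These are disjoint, so $W$ has measure $R$. The fundamental theorem of calculus gives
\[
RV^2\|a\|^2\le\sum_{j\le R}|D_a(\chi_j,t_j)|^2\le\int_W\big(|D_a|^2+2|D_aD_{a'}|\big)\,d\xi ,
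\]
where $a'_n=a_n\log n$. We apply Cauchy's inequality and Theorem \ref{thm-set}, with $T+1$ in place of $T$. This gives $RV^2\ll_\eps(QN)^\eps(N+(QR\Delta^\theta)^{1/2})$, and the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-energy}]
Let $a$ be the indicator function of $A$. Then $\|a\|^2=|A|$ and $|D_a|\le|A|^{1/2}\|a\|$.

For (1) we take $q=1$ and $T=N^2/H$, so that $\Delta=1+H$. We sum \eqref{distribution} over dyadic $V\le|A|^{1/2}$ to obtain
\[
\int_{-T}^T|D_a|^4\,dt\ll_\eps N^\eps|A|^2\big(N|A|+TH^{1/2}\big).
\]
Every solution has $|\log(n_1n_2/n_3n_4)|\le4/T$. The integral $\int_{-T}^T(1-|t|/T)e^{itv}\,dt$ is non-negative for all real $v$, and is at least $T/5$ for $|v|\le4/T$. So the number of solutions is at most $5T^{-1}\int_{-T}^T|D_a|^4\,dt$, which gives (1).

In (2) the number of solutions equals $\varphi(q)^{-1}\sum_\chi|D_a(\chi,0)|^4$. We argue in the same way, using Corollary \ref{cor-large} with $T=1$ in place of \eqref{distribution}.
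\end{proof}

\section{Table of exponents}\label{table}

We return to the situation of \eqref{classical}, with $|a_n|\le1$ and $T=N^\tau$. Each entry $\rho$ of Table \ref{exponents} stands for the bound $R\ll_\eps N^{\rho+\eps}$. For $1\le\tau\le2$, Corollary \ref{cor-large} gives
\[
\rho=\max\big(2-2\sigma,\ (1-\theta)\tau+2+2\theta-4\sigma\big).
\]
The columns for \eqref{classical} and \eqref{guthmaynard} are unconditional. The column $\theta=\frac78$ relies on \cite{OAI}, and the column $\theta=\frac12$ on the Lindel\"of Hypothesis for Dirichlet $L$-functions. The last column is the exponent $2-2\sigma$ conjectured for bounded coefficients.

\begin{table}[ht]
\centering
\caption{Exponents $\rho$ in the bound $R\ll N^{\rho+\eps}$}
\label{exponents}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$\tau$ & $\sigma$ & \eqref{classical} & \eqref{guthmaynard} & $\theta=7/8$ & $\theta=1/2$ & conjectured\\
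\hline
$1.2$ & $0.75$ & $0.7$ & $0.6$ & $0.900$ & $0.6$ & $0.5$\\
$1.4$ & $0.75$ & $0.9$ & $0.8$ & $0.925$ & $0.7$ & $0.5$\\
$1.4$ & $0.70$ & $1.0$ & $1.0$ & $1.125$ & $0.9$ & $0.6$\\
$1.6$ & $0.75$ & $1.0$ & $1.0$ & $0.950$ & $0.8$ & $0.5$\\
$1.6$ & $0.70$ & $1.2$ & $1.2$ & $1.150$ & $1.0$ & $0.6$\\
$1.6$ & $0.65$ & $1.3$ & $1.4$ & $1.350$ & $1.2$ & $0.7$\\
$1.8$ & $0.75$ & $1.0$ & $1.2$ & $0.975$ & $0.9$ & $0.5$\\
$1.8$ & $0.70$ & $1.2$ & $1.4$ & $1.175$ & $1.1$ & $0.6$\\
$1.8$ & $0.60$ & $1.6$ & $1.8$ & $1.575$ & $1.5$ & $0.8$\\
\hline
\end{tabular}
\end{table}

\begin{thebibliography}{99}

\bibitem{AC} N. Alon and F. R. K. Chung, \emph{Explicit construction of linear sized tolerant networks}, Discrete Math. \textbf{72} (1988), 15--19.

\bibitem{Alp} L. Alp\"oge, announcement of a proof of the Riemann hypothesis, 20 November 2026, as cited in V. Pavlenkov, arXiv:2611.37453.

\bibitem{Bou91} J. Bourgain, \emph{Remarks on Montgomery's conjectures on Dirichlet sums}, Geometric aspects of functional analysis (1989--90), Lecture Notes in Math. 1469, Springer, 1991, 153--165.

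\bibitem{Bou00} J. Bourgain, \emph{On large values estimates for Dirichlet polynomials and the density hypothesis for the Riemann zeta function}, Internat. Math. Res. Notices (2000), 133--146.

\bibitem{CGL} B. Chen, V. Gupta and Y. C. Li, \emph{Large value estimates for Dirichlet polynomials with characters and zero density of Dirichlet $L$-functions}, arXiv:2507.08296.

\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{Asymptotic large sieve}, arXiv:1105.1176.

\bibitem{Gal} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{GM} L. Guth and J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, Ann. of Math. (2) \textbf{203} (2026), 623--675.

\bibitem{HT} G. Hal\'asz and P. Tur\'an, \emph{On the distribution of roots of Riemann zeta and allied functions, I}, J. Number Theory \textbf{1} (1969), 121--137.

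\bibitem{HB79} D. R. Heath-Brown, \emph{A large values estimate for Dirichlet polynomials}, J. London Math. Soc. (2) \textbf{20} (1979), 8--18.

\bibitem{HB95} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{Hux} M. N. Huxley, \emph{On the difference between consecutive primes}, Invent. Math. \textbf{15} (1972), 164--170.

\bibitem{Ing} A. E. Ingham, \emph{On the difference between consecutive primes}, Quart. J. Math. Oxford \textbf{8} (1937), 255--266.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Jut} M. Jutila, \emph{Zero-density estimates for $L$-functions}, Acta Arith. \textbf{32} (1977), 55--62.

\bibitem{KLN} H. Kadiri, A. Lumley and N. Ng, \emph{Explicit zero density for the Riemann zeta function}, J. Math. Anal. Appl. \textbf{465} (2018), 22--46.

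\bibitem{Mon71} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, Springer, 1971.

\bibitem{Mon94} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS Regional Conf. Ser. in Math. 84, Amer. Math. Soc., 1994.

\bibitem{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 30 September 2026, \texttt{github.com/openai/math}.

\bibitem{Tit} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., revised by D. R. Heath-Brown, Oxford University Press, 1986.

\bibitem{Out} \emph{Why physics did not prove the Riemann hypothesis: lessons from 2026. Research outlook}, arXiv:2612.45167.

\end{thebibliography}

\end{document}
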